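\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\operatorname{M}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pos}{\operatorname{pos}}

\begin{document}
\title{Bilinear ergodic series and return times along the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ergodic bilinear Hilbert transform along the primes converges almost everywhere, and obeys maximal and variational estimates, on $L^{p_1}\times L^{p_2}$ whenever $1<p_1,p_2<\infty$ and $1/p_1+1/p_2<3/2$. The main tool is a multi-frequency bilinear maximal inequality, which we derive from the maximal Bessel inequality of Demeter, Tao and Thiele. We also prove the return times theorem along the primes in the same range of exponents.
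\end{abstract}

\maketitle

\section{Introduction}

Let $(X,T)$ be a dynamical system, that is, a complete probability space with an invertible measure-preserving map. An even weight $w:\Z\to\mathbf C$ and a real number $N>0$ determine the bilinear average and the truncated bilinear series
\begin{align*}
A^w_N(f,g)(x)&:=\frac1N\sum_{0<n\le N}w(n)f(T^nx)g(T^{-n}x),\\
H^w_N(f,g)(x)&:=\sum_{0<|n|\le N}\frac{w(n)}{n}f(T^nx)g(T^{-n}x).
\end{align*}
We use the same notation on $\Z$, with counting measure and $Tx=x+1$. Our concern is the weight $\Lambda$, defined by $\Lambda(n):=\log|n|$ if $|n|$ is prime and $\Lambda(n):=0$ otherwise.

Convergence as $N\to\infty$ will be measured by the variation norm
$$V^r(a_N):=\sup_N|a_N|+\sup_{N_0<\dots<N_J}\Big(\sum_i|a_{N_i}-a_{N_{i-1}}|^r\Big)^{1/r}.$$
For $r<\infty$, an estimate
\begin{equation}\label{var}
\|V^r(B_N(f,g))\|_p\lesssim\|f\|_{p_1}\|g\|_{p_2}
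\end{equation}
gives both a maximal inequality and almost everywhere convergence for the family $B_N$. The exponents will lie in the range
\begin{equation}\label{range}
1<p_1,p_2<\infty,\qquad \frac1p:=\frac1{p_1}+\frac1{p_2}<\frac32.
\end{equation}

\subsection{The constant weight}
Bourgain \cite{B2} proved that $A^1_N(f,g)$ converges almost everywhere for bounded $f,g$. Lacey \cite{La} bounded the maximal operators associated with the averages and with the singular integral in the range \eqref{range}. Demeter, Tao and Thiele \cite{DTT} extended his method to multilinear averages, and formulated its central step as a maximal Bessel inequality for forests of tiles. Almost everywhere convergence of $H^1_N$ is due to Demeter \cite{D1}.

Let $r_*=r_*(p_1,p_2)$ be the infimum of those $r>2$ for which $A^1_N$ satisfies \eqref{var} on $\Z$. Do, Oberlin and Palsson \cite{DOP} showed that $r_*<\infty$ throughout \eqref{range}. Sharper variation exponents have been obtained by Becker and Durcik \cite{BD}.

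\subsection{Prime times}
For one function, the averages along the primes were treated by Bourgain and by Wierdl \cite{W}, and the series by Mirek and Trojan \cite{MT}. Krause, Mousavi, Tao and Ter\"av\"ainen \cite{KMTT} handled bilinear prime averages in which one iterate is a nonlinear polynomial. When both iterates are linear the operators are modulation invariant, and progress is recent. Fornal and Krause \cite{FK} proved almost everywhere convergence of the bilinear prime averages of bounded functions. Fragkos, Krause, Lacey, Miheisi and Sun \cite{FKLMS} proved norm estimates for the untruncated operator $H^\Lambda_\infty$ on $\Z$. They left open the maximal truncations, and with them the pointwise ergodic theory of the series.

\subsection{Return times}
Bourgain's return times theorem (see the appendix to \cite{B1}) concerns the averages
\begin{equation}\label{rt}
\frac1N\sum_{0<n\le N}w(n)f(T^nx)g(S^ny)
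\end{equation}
with $w=1$. Given $f\in L^{p_1}(X)$, it provides a single set of full measure of points $x$ for which \eqref{rt} converges for every system $(Y,S)$, every $g\in L^{p_2}(Y)$ and almost every $y$. The original range $1/p_1+1/p_2\le1$ was enlarged to $p_1>1$, $p_2\ge2$ in \cite{DLTT}, and to \eqref{range} in \cite{D2}. For $w=\Lambda$, the closest results we know are the Wiener--Wintner theorem of \cite{FFKLMS}, which corresponds to circle rotations $S$, and the variational Carleson theorem of \cite{FKMS}.

\subsection{Main results}
Our first theorem settles the problem left open in \cite{FKLMS}.

\begin{theorem}\label{main}
Assume \eqref{range}. There is $R=R(p_1,p_2)<\infty$ such that, for $r>R$, both $H^\Lambda_N$ and $A^\Lambda_N$ satisfy \eqref{var} on $\Z$ and on every dynamical system. If $p\ge1$ one can take $R=r_*(p_1,p_2)$. In particular, the series
$$\sum_{n\ \mathrm{prime}}\frac{\log n}{n}\big(f(T^nx)g(T^{-n}x)-f(T^{-n}x)g(T^nx)\big)$$
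converges almost everywhere for all $f\in L^{p_1}(X)$ and $g\in L^{p_2}(X)$.
\end{theorem}

\begin{theorem}\label{return}
Assume \eqref{range}, and let $f\in L^{p_1}(X)$. There is a set $X_0\subseteq X$ of full measure such that, for every $x\in X_0$, every dynamical system $(Y,S)$ and every $g\in L^{p_2}(Y)$, the averages \eqref{rt} with $w=\Lambda$ converge for almost every $y$.
\end{theorem}

\begin{remark}
By partial summation, the convergence statements for averages also hold for unweighted averages over the first $N$ primes. All convergence statements extend to $p_i=\infty$ by inclusion. We do not prove \eqref{var} at those endpoints.
\end{remark}

The circle method reduces both theorems to weights $\Lambda_Q$ made of about $Q^2$ characters $e^{2\pi i\theta n}$, with coefficients of size about $1/Q$. Each character gives a modulated copy of the unweighted operator. The triangle inequality therefore loses a factor $Q$, whereas we need to gain a power of $Q$.

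For Theorem \ref{main} we use the fact that the maximal Bessel inequality of \cite{DTT} involves one function at a time, and does not depend on the position of the singular line of the multiplier. Trees can thus be selected for each function once, for all $\theta$ simultaneously. Counting these trees in short frequency intervals reduces the maximal operator to a positive trilinear form on $\Z$ (Theorem \ref{third}). That form is small because the rationals of height $Q$ have little additive structure.

Sections \ref{s2} and \ref{s3} reduce both theorems to estimates on $\R$ for one value of $Q$. Section \ref{s4} contains the arithmetic. Sections \ref{s5} and \ref{s6} contain the time-frequency analysis and finish the proof of Theorem \ref{main}. In Section \ref{s7} we finish the proof of Theorem \ref{return}. There we use the two inequalities that underlie the maximal Bessel inequality, namely those of Bourgain and of Rademacher--Menshov. An appendix deduces the unweighted estimate for $H^1_N$ from \cite{DOP}.

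\section{Circle method reductions}\label{s2}

We write $e(t):=e^{2\pi it}$, and $\M$ for the Hardy--Littlewood maximal operator on $\R$ or $\Z$. The positive constants $c,C$, and those implicit in $\lesssim$, may depend on the exponents and may change from line to line. For $f$ on $\Z$ put
$$R^w_qf(x):=\sup_{\|g\|_{\ell^q}\le1}\Big\|\sup_N\Big|\frac1N\sum_{0<n\le N}w(n)f(x+n)g(y+n)\Big|\Big\|_{\ell^q_y}.$$

\begin{theorem}[Unweighted estimates]\label{known}
Assume \eqref{range}.
\begin{itemize}
\item[(i)] If $r>r_*$, then $A^1_N$ and $H^1_N$ satisfy \eqref{var} on $\Z$.
\item[(ii)] If $p_2\le2$, then $R^1_{p_2}$ is bounded on $\ell^{p_1}$.
\end{itemize}
\end{theorem}

Part (i) follows from \cite{DOP}; see the appendix. Part (ii) is proved on $\R$ in \cite{DLTT} for $p_2=2$ and in \cite{D2} for $p_2<2$. It passes to $\Z$ by testing on non-negative step functions.

Let $\mathfrak c_q(n):=\sum_{a\in(\Z/q\Z)^\times}e(an/q)=\sum_{d\mid(q,n)}d\mu(q/d)$ be the Ramanujan sum. For $Q=1,2,4,\dots$, the pieces of Heath-Brown's approximation to $\Lambda$ are
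\begin{equation}\label{LQ}
\Lambda_Q(n):=\sum_{Q/2<q\le Q}\frac{\mu(q)}{\varphi(q)}\mathfrak c_q(n)=\sum_{d\le Q}\alpha_d\,d1_{d\mid n},\qquad|\alpha_d|\lesssim\frac{\log2Q}{d}.
\end{equation}
Hence $|\Lambda_Q|\lesssim(\log2Q)\tau_Q$, where $\tau_Q(n):=\#\{d\le Q:d\mid n\}$. For each integer $s\ge1$ we have, uniformly in $N$,
\begin{equation}\label{mom}
\frac1N\sum_{0<n\le N}\tau_Q(n)^s\le\sum_{d_1,\dots,d_s\le Q}\frac1{\operatorname{lcm}(d_1,\dots,d_s)}\lesssim_s(\log2Q)^{C_s}.
\end{equation}

Put $Q(k):=\exp((\log2^k)^{1/10})$ and $\mathcal E_k:=1_{[1,2^k]}(\Lambda-\sum_{Q\le Q(k)}\Lambda_Q)$. Write $\Delta_hF(n):=F(n)\overline{F(n+h)}$, so that $\|F\|_{U^3}^8=\sum_h\|\widehat{\Delta_hF}\|_4^4$. We use the following estimate from \cite[Section 3]{FFKLMS}: for every $A$,
\begin{equation}\label{U3}
\|\mathcal E_k\|_{U^3}\lesssim_A2^{k/2}(1+k)^{-A}.
\end{equation}
It is stated there for the von Mangoldt function. Higher prime powers may be dropped because $\|F\|_{U^3}\le\|F\|_{\ell^2}$.

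Let $N_Q:=2^{k-1}$, where $k\ge0$ is least with $Q\le Q(k)$. This number grows faster than any power of $Q$. Away from the origin,
\begin{equation}\label{split}
\Lambda=\sum_Qw_Q+\sum_{k\ge0}\tilde w_k,
\end{equation}
where $w_Q(n):=\Lambda_Q(n)1_{|n|>N_Q}$ and $\tilde w_k(n):=\mathcal E_k(|n|)1_{|n|>2^{k-1}}$.

\begin{theorem}[First reduction]\label{first}
The following hold on $\Z$ for large $Q$.
\begin{itemize}
\item[(i)] If $|\frac1{p_1}-\frac12|+|\frac1{p_2}-\frac12|<\frac12$, $|f|\le1_{E_1}$ and $|g|\le1_{E_2}$, then
$$\Big\|\sup_N\big(|A^{w_Q}_N(f,g)|+|H^{w_Q}_N(f,g)|\big)\Big\|_{\ell^{p,\infty}}\lesssim Q^{-c}|E_1|^{1/p_1}|E_2|^{1/p_2}.$$
\item[(ii)] If $|f|\le1_E$, then $|\{R^{w_Q}_2f>Q^{-c}\}|\lesssim Q^{-c}|E|$.
\end{itemize}
\end{theorem}

We shall interpolate as follows. Restricted weak type bounds at two points $(1/p_1,1/p_2)$ give their geometric means along the joining segment. Such bounds at the vertices of a triangle give strong bounds in its interior, by \cite{GK} applied to the linearized maximal operators. Finally, for $r>r_0$,
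\begin{equation}\label{logconv}
V^r(a_N)\lesssim V^{r_0}(a_N)^{r_0/r}\big(\sup_N|a_N|\big)^{1-r_0/r}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{first}]
By Calder\'on transference (see \cite[Section 2]{DOP}) it is enough to work on $\Z$. Let $B$ stand for $A$ or $H$.

We begin with $\tilde w_k$. Bernstein's inequality, H\"older's inequality and \eqref{U3} give
\begin{equation}\label{unif}
\sum_h\|\widehat{\Delta_h\mathcal E_k}\|_\infty\lesssim2^{k/4}\sum_{|h|<2^k}\|\widehat{\Delta_h\mathcal E_k}\|_4\lesssim2^k\|\mathcal E_k\|_{U^3}^2\lesssim_A2^{2k}(1+k)^{-2A}.
\end{equation}
Expanding the square and using Plancherel's theorem, we have for every $\beta$
\begin{align*}
\sum_x\Big|\sum_n\mathcal E_k(n)e(n\beta)f(x+n)g(x-n)\Big|^2
&\le\sum_h\|\widehat{\Delta_h\mathcal E_k}\|_\infty\|\Delta_hf\|_2\|\Delta_{-h}g\|_2\\
&\lesssim_A2^{2k}(1+k)^{-2A}\|f\|_4^2\|g\|_4^2.
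\end{align*}
For any finitely supported $a$ and any interval $J\subseteq[1,2^k]$,
\begin{equation}\label{complete}
\Big|\sum_{n\in J}a(n)\Big|\le\int_{-1/2}^{1/2}\min(2^k,|\beta|^{-1})\Big|\sum_na(n)e(n\beta)\Big|\,d\beta,
\end{equation}
and the weight in this integral has mass $O(1+k)$. After partial summation, we conclude that $\sup_N|B^{\tilde w_k}_N|$ maps $\ell^4\times\ell^4$ to $\ell^2$ with norm $O_A((1+k)^{1-A})$.

On the other hand,
$$V^1(B^{\tilde w_k}_N(f,g)(x))\lesssim2^{-k}\sum_n|\tilde w_k(n)f(x+n)g(x-n)|.$$
Apply H\"older's inequality in $n$, then \eqref{mom} with $s$ large and Theorem \ref{known}(i) at $(p_1/s',p_2/s')$. This shows that the right side has norm $O((1+k)^C)$ at every point of \eqref{range}. Since $A$ is arbitrary, interpolation gives \eqref{var} for $B^{\tilde w_k}_N$ with constant $O((1+k)^{-10})$, for all $r>1$.

Now consider $w_Q$. For $N\le N_Q$ the operators vanish, and for $N>N_Q$
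\begin{equation}\label{cut}
A^{w_Q}_N=A^{\Lambda_Q}_N-\tfrac{N_Q}{N}A^{\Lambda_Q}_{N_Q},\qquad H^{w_Q}_N=H^{\Lambda_Q}_N-H^{\Lambda_Q}_{N_Q}.
\end{equation}
The operator with weight $d1_{d\mid n}$ acts as $B^1_{N/d}$ on each residue class modulo $d$. Hence \eqref{LQ} and Theorem \ref{known}(i) give \eqref{var} for $B^{w_Q}_N$ with any exponent $r_0>r_*$. The constant is $O(\log^22Q)$ if $p\ge1$, and $O(Q^2)$ if $p<1$.

The region \eqref{range} is the convex hull of the open triangle $p>1$ and the open square in Theorem \ref{first}(i). Each of its points is a convex combination giving positive weight to the square. So $\sup_N|B^{w_Q}_N|$ has norm $O(Q^{-c})$ at each point of \eqref{range}. By \eqref{logconv}, the same is true of $V^r(B^{w_Q}_N)$ for all $r>r_*$ if $p\ge1$, and for all large $r$ if $p<1$. Summing the $\min(p,1)$-th powers of these bounds over \eqref{split} completes the proof.
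\end{proof}

\begin{proof}[Proof of Theorem \ref{return} assuming Theorem \ref{first}]
We may assume $p_2\le2$. We claim that
\begin{equation}\label{Rsum}
\|R^{w_Q}_{p_2}\|_{\ell^{p_1}\to\ell^{p_1}}\lesssim Q^{-c},\qquad\|R^{\tilde w_k}_{p_2}\|_{\ell^{p_1}\to\ell^{p_1}}\lesssim(1+k)^{-10}.
\end{equation}
The first norm is $O(\log^22Q)$, by \eqref{LQ}, Theorem \ref{known}(ii) and splitting into residue classes. The second is $O((1+k)^C)$, by Minkowski's inequality and \eqref{mom}.

Suppose first that $p_2=2$. Let $|f|\le1_E$, and split $R^{w_Q}_2f$ at height $Q^{-c}$. For the lower part use the logarithmic bound at an exponent below $p_1$. For the upper part use it at an exponent above $p_1$, together with H\"older's inequality and Theorem \ref{first}(ii). This gives $\|R^{w_Q}_2f\|_{p_1}\lesssim Q^{-c}|E|^{1/p_1}$ for every $1<p_1<\infty$, and Marcinkiewicz interpolation gives the first claim.

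Next, \eqref{complete} and Plancherel's theorem imply
\begin{align*}
\big((1+k)^{-1}2^kR^{\tilde w_k}_2f(x)\big)^2&\lesssim\sup_\beta\Big|\sum_n\mathcal E_k(n)f(x+n)e(n\beta)\Big|^2\\
&\le\sum_h\Big|\sum_n\Delta_h\mathcal E_k(n)\Delta_hf(x+n)\Big|,
\end{align*}
the last step being as in \cite{FFKLMS}. By \eqref{unif}, $R^{\tilde w_k}_2$ has norm $O_A((1+k)^{1-A})$ on $\ell^4$. Interpolation gives the second claim.

If $p_2<2$, choose $q<p_2$ so that $(p_1,q)$ satisfies \eqref{range}. The Riesz--Thorin theorem gives the pointwise bound $R^w_{p_2}f\le(R^w_qf)^{1-t}(R^w_2f)^t$ for some $t>0$, and \eqref{Rsum} follows from H\"older's inequality.

For $f\in L^{p_1}(X)$, let $\mathcal R^wf(x)$ be the value at $0$ of $R^w_{p_2}$ applied to the sequence $f(T^nx)$. Transference on $X$ and \eqref{Rsum} show that
\begin{equation}\label{finite}
\sum_Q\mathcal R^{w_Q}f(x)+\sum_k\mathcal R^{\tilde w_k}f(x)<\infty
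\end{equation}
for almost every $x$. Let $X_0$ consist of those $x$ which satisfy \eqref{finite} and are good for the unweighted return times theorem for $f$ and $T^d$, for every $d\ge1$.

Fix $x\in X_0$, $(Y,S)$ and $g$. By \eqref{LQ}, the averages \eqref{rt} converge for almost every $y$ when $w$ is any one term of \eqref{split}. By transference on $Y$, the supremum in $N$ of \eqref{rt} has $L^{p_2}(Y)$ norm at most $\mathcal R^wf(x)\|g\|_{p_2}$. By \eqref{finite} these suprema are summable for almost every $y$, and dominated convergence for series finishes the proof.
\end{proof}

\section{Passage to the real line}\label{s3}

From now on $Q$ is large. Let $L$ be the largest power of two not exceeding $N_Q^{1/3}$; we may assume that $L$ exceeds any given power of $Q$. Let $\Theta$ be the set of rationals in $[0,1)$ with denominator at most $Q$, and consider any function
\begin{equation}\label{Wdef}
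W(t)=\sum_{\theta\in\Theta}\gamma_\theta e(\theta t),\qquad|\gamma_\theta|\lesssim Q^{-1}\log Q.
\end{equation}
For a kernel $K$ write $K_k(t):=2^{-k}K(2^{-k}t)$ and $\|K\|_{(B)}:=\sup_t(1+|t|)^B|K(t)|$. Fix a large power of two $C_0\ge100$. Define
\begin{align*}
T^*_\psi(f_1,f_2)(x)&:=\sup_{2^{k'}\ge L}\Big|\sum_{k\ge k'}\int f_1(x+t)f_2(x-t)W(t)\psi_k(t)\,dt\Big|,\\
R^*_Kf(x)&:=\sup_{\|g\|_2\le1}\Big\|\sup_{2^k\ge L^2}\Big|\int f(x+t)g(y+t)W(t)K_k(t)\,dt\Big|\Big\|_{L^2_y}.
\end{align*}

\begin{theorem}[Second reduction]\label{second}
Let $s_1,s_2,s_3>2$ satisfy $\sum1/s_i=1$, and let $0\le b_i<1-2/s_i$ for $i=1,2$. There are $B\ge5$ and $c>0$ with the following properties.
\begin{itemize}
\item[(i)] Let $\psi$ be Schwartz, with $\hat\psi$ supported in $\{C_0\le|\xi|\le4C_0\}$. Let $E_1,E_2,E_3\subset\R$ have finite measure. For $i=1,2$, let $|f_i|\le1_{E_i}$ and $\lambda_i:=\sup_{E_3}\M1_{E_i}$. Then
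\begin{equation}\label{goal}
\int_{E_3}T^*_\psi(f_1,f_2)\lesssim Q^{-c}\|\psi\|_{(B)}\lambda_1^{b_1}\lambda_2^{b_2}\prod_{i=1}^3|E_i|^{1/s_i}.
\end{equation}
\item[(ii)] Let $K$ be Schwartz, with $\hat K$ supported in $[-4C_0,4C_0]$. Then $\|R^*_Kf\|_2\lesssim Q^{-c}\|K\|_{(B)}\|f\|_2$ for $f\in L^1\cap L^2(\R)$.
\end{itemize}
\end{theorem}

To use this we must smooth the truncations. Let $\hat K^A$ be even and smooth, equal to $1$ on $[-2C_0,2C_0]$ and supported in $[-4C_0,4C_0]$. Let $\hat K^H:=-\pi i\operatorname{sgn}\cdot\hat K^A$. These kernels are smooth versions of $\kappa^A:=1_{(0,1]}$ and $\kappa^H(t):=t^{-1}1_{|t|>1}$.

For $K=K^A$ or $K^H$, the function $\psi=K-K_1$ is as in (i), and $K_{k'}=\sum_{k\ge k'}\psi_k$. Put $\psi^y:=(K^A-K^A_1)(\cdot-y)$ for $y\in\R$.

Fix an even, bounded $\varpi\ge0$ supported in $[-\frac14,\frac14]$ with positive integral. Then $\hat\varpi\gtrsim1$ on $[0,1]$. Dividing the coefficient of $e(\theta n)$ in $\Lambda_Q$ by $\hat\varpi(\theta)$, we obtain a function $W$ as in \eqref{Wdef} with
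\begin{equation}\label{WL}
\int\varpi(t-n)W(t)\,dt=\Lambda_Q(n)\qquad(n\in\Z).
\end{equation}
For a finitely supported sequence $h$ and $u>1$, set
\begin{align*}
S_Kh&:=\sup_{2^k\ge L^2}\Big|\int\sum_nh(n)\varpi(t-n)W(t)K_k(t)\,dt\Big|,\\
[h]_u&:=\sup_{N\ge1}\Big(\frac1N\sum_{|n|\le N}|h(n)|^u\Big)^{1/u}.
\end{align*}

\begin{lemma}[Smoothing]\label{smooth}
Let $\delta=2^{-l_0}\in[Q^{-1},1]$. There is a positive measure $\mathfrak m$ on $\R$, independent of $h$, with $\int(1+|y|)^Bd\mathfrak m(y)\lesssim\delta^{-B-1}$, such that for $(\kappa,K)=(\kappa^A,K^A)$ or $(\kappa^H,K^H)$,
$$\sup_{N\ge N_Q}\Big|\frac1N\sum_nh(n)\Lambda_Q(n)\kappa\Big(\frac nN\Big)\Big|\lesssim S_Kh+\int S_{\psi^y}h\,d\mathfrak m(y)+\delta^c(\log Q)^C[h]_u.$$
\end{lemma}

\begin{proof}
Write $N=2^ks$ with $1\le s<2$, and put $D:=s^{-1}\kappa(\cdot/s)-K$. The kernel in question is $K_k+D_k$. The function $D$ has mean zero and is smooth off $\{0,\pm s\}$. There $D$ and $D'$ are bounded and rapidly decaying, uniformly in $s$. Decompose
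$$D=\sum_{l=-l_0}^{l_0-1}D*\psi^0_l+(D-D*K^A_{-l_0})+D*K^A_{l_0}.$$
The last two terms are bounded by constant multiples of
$$(1+|t|)^{-3}\sum_{z\in\{0,\pm s\}}(1+|t-z|/\delta)^{-1}\qquad\text{and}\qquad\delta^2(1+\delta|t|)^{-3}.$$
Choose $v$ with $1/u+2/v=1$. By \eqref{mom}, the normalized $\ell^v$ norm of $\Lambda_Q$ on $[-N',N']$ is $O((\log Q)^C)$ for $N'\ge N_Q$; the point $n=0$ is harmless because $N_Q\ge Q^v$. Since $\delta2^k\ge1$, H\"older's inequality on dyadic annuli shows that these two terms contribute $O(\delta^{1/v}(\log Q)^C[h]_u)$.

For the other terms we have
$$(D*\psi^0_l)_k=\int D(z)(\psi^{2^{-l}z})_{k+l}\,dz,\qquad 2^{k+l}\ge L^2.$$
Let $\mathfrak m$ be the sum over $l$ of the images of $(1+|z|)^{-B-2}dz$ under $z\mapsto2^{-l}z$. It has the stated moment bound.

It remains to replace sums in $n$ by the integrals defining $S_K$ and $S_{\psi^y}$. The derivatives of $K$ and $\psi^y$ are $O((1+|t|)^{-2})$ and $O((1+|y|)^2(1+|t|)^{-2})$ respectively. By \eqref{WL}, the total error is therefore $O(Q^2L^{-2}\delta^{-B-1}[h]_u)=O(\delta[h]_u)$.
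\end{proof}

\begin{proof}[Proof of Theorem \ref{first} assuming Theorem \ref{second}]
Let $J:=[-\frac18,\frac18]$, and extend sequences to $\R$ by $\tilde f:=\sum_nf(n)1_{n+J}$. We take $\delta$ comparable to $Q^{-c'}$ with $c'>0$ small. By \eqref{cut}, we need only estimate the left side in Lemma \ref{smooth}.

For (i), take $h(n)=f(m+n)g(m-n)$ and $\varpi(t)=\int_J1_J(x+t)1_J(x-t)\,dx$. Then
$$\sum_nh(n)\varpi(t-n)=\int_{m+J}\tilde f(x+t)\tilde g(x-t)\,dx.$$
So each of $S_Kh$ and $S_{\psi^y}h$ is at most $2\int_{m+J}T^*_\psi(\tilde f,\tilde g)$, for the corresponding $\psi$.

The hypothesis on $p_1,p_2$ lets us choose $s_1,s_2$ with $1/s_i<\min(1/p_i,1-1/p_i)$ and $1/s_1+1/s_2>1/2$. This determines $s_3>2$, and $b_i:=1/p_i-1/s_i$ lies in $(0,1-2/s_i)$.

Let $E\subset\Z$ be finite. For $u$ close to $1$, apply the Hardy--Littlewood inequality and Theorem \ref{known}(i) at $(p_1/u,p_2/u)$. They provide $E'\subseteq E$ with $|E'|\ge|E|/2$ such that, for $m\in E'$,
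$$\M1_{E_i}(m)\lesssim|E_i|/|E|,\qquad[h]_u\lesssim|E_1|^{1/p_1}|E_2|^{1/p_2}|E|^{-1/p}.$$
Sum the inequality of Lemma \ref{smooth} over $m\in E'$, and use \eqref{goal} for the sets $E_1+J$, $E_2+J$, $E'+J$. The result is
$$\lesssim\big(Q^{-c}\delta^{-B-1}+\delta^c(\log Q)^C\big)|E_1|^{1/p_1}|E_2|^{1/p_2}|E|^{1-1/p}.$$
Taking $E$ inside a level set of the maximal function gives (i).

For (ii), take $h(n)=f(m+n)g(m'+n)$ and $\varpi=(1_J*1_J)^2$. Then
$$\sum_nh(n)\varpi(t-n)=\int_{m+J}\int_{m'+J}\tilde f(x+t)\tilde g(y+t)\,dy\,dx,$$
and $[h]_{3/2}\lesssim(\M|g|^{3/2}(m'))^{2/3}$. Taking $\ell^2$ norms in $m'$, we obtain
$$R^{w_Q}_2f(m)\lesssim\int_{m+J}\Big(R^*_{K^A}\tilde f+\int R^*_{\psi^y}\tilde f\,d\mathfrak m(y)\Big)+\delta^c(\log Q)^C.$$
The first term has $\ell^2$ norm $O(Q^{-c}\delta^{-B-1}|E|^{1/2})$. Chebyshev's inequality now gives (ii).
\end{proof}

\section{Additive structure of the frequencies}\label{s4}

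For $\Gamma:\Z\to[0,\infty)$ and $\vec\rho=(\rho_1,\rho_2,\rho_3)$, let $\|\Gamma\|_{\vec\rho}$ be the best constant in
$$\sum_{j_1,j_2}\Gamma(j_2-j_1)u_1(j_1)u_2(j_2)u_3(j_1+j_2)\le\|\Gamma\|_{\vec\rho}\prod_{i=1}^3\|u_i\|_{\ell^{\rho_i}},\qquad u_i\ge0.$$
Let $\mathcal G:=\{\lfloor L\theta\rfloor:\theta\in\Theta\}$. The map from $\Theta$ to $\mathcal G$ is injective, since $L\ge Q^2$.

\begin{lemma}\label{arith}
The following hold for $Q$ large depending on the exponents.
\begin{itemize}
\item[(i)] If $s\ge2$ is an integer and $\frac1r=\frac12-\frac1{2s}$, then $\|1_{\mathcal G}*v\|_r\lesssim Q(\log Q)^C\|v\|_2$.
\item[(ii)] If all $\rho_i>2$ and $\sum1/\rho_i>1$, then $\|1_{\mathcal G}\|_{\vec\rho}\lesssim Q^{1-c}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that two sums of $s$ elements of $\mathcal G$ agree. The corresponding sums of rationals differ by less than $s/L\le Q^{-2s}$, so they agree too. Since $|\sum_{q\le Q}\mathfrak c_q|\le Q\tau_Q$, it follows from \eqref{mom} that
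\begin{equation}\label{energy}
\|\widehat{1_{\mathcal G}}\|_{2s}^{2s}\le\lim_{N\to\infty}\frac1N\sum_{0<n\le N}\Big|\sum_{q\le Q}\mathfrak c_q(n)\Big|^{2s}\lesssim Q^{2s}(\log Q)^C.
\end{equation}
The inequalities of Hausdorff--Young and H\"older now give (i).

For (ii) we first treat $\vec\rho=(2,2,2)$. Normalize $\|u_i\|_2=1$. Put $U_h(j):=u_1(j)u_1(j-h)$, $U'_h(j):=u_2(j)u_2(j+h)$ and $\mathcal G_h:=\mathcal G\cap(\mathcal G-2h)$. By Cauchy--Schwarz in $j_1+j_2$, the square of the form is at most
$$\sum_h\sum_{j_1,j_2}1_{\mathcal G_h}(j_2-j_1)U_h(j_1)U'_h(j_2).$$
The inner sum is at most $\|U_h\|_1\|U'_h\|_1\le1$. It is also at most $|\mathcal G_h|\|U_h\|_2\|U'_h\|_2$, and $\sum_h\|U_h\|_2\|U'_h\|_2\le1$. Separating the $h$ with $|\mathcal G_h|>Q^{4/3}$, we bound the total by
$$Q^{4/3}+Q^{-8/3}\sum_h|\mathcal G_h|^2\lesssim Q^{4/3}(\log Q)^C,$$
by \eqref{energy} with $s=2$. Thus $\|1_{\mathcal G}\|_{(2,2,2)}\lesssim Q^{2/3}(\log Q)^C$.

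Next bound one of the $u_i$ by its supremum. What remains is a sum over $j\in\Z$ and $a\in\mathcal G$ of $u_1(j)u_2(j+a)$, of $u_1(j)u_3(2j+a)$, or of $u_2(j)u_3(2j-a)$. So (i) gives the bound $Q(\log Q)^C$ at three points $(1/\rho_i)_i$, which tend to the permutations of $(\frac12,\frac12,0)$ as $s\to\infty$. The region in (ii) is the interior of the tetrahedron spanned by these permutations and $(\frac12,\frac12,\frac12)$. Multilinear interpolation, with $s$ large, proves (ii).
\end{proof}

The arithmetic can now be separated from the analysis.

\begin{theorem}[Third reduction: a multi-frequency inequality]\label{third}
In the definition of $T^*_\psi$, let $L\ge1$ be any power of two, $\Theta\subset\R$ any finite set, and $\gamma_\theta$ any coefficients. Put
$$\Gamma(j):=\sum_{\theta:\lfloor L\theta\rfloor=j}|\gamma_\theta|.$$
Suppose that $\sum1/s_i=1$, $2<\rho_i<s_i\le2\rho_i$ and $0\le b_i<1-2/\rho_i$. Then \eqref{goal} holds with $Q^{-c}$ replaced by $\|\Gamma\|_{\vec\rho}$. The implied constant and $B$ do not depend on $L$, $\Theta$ or the $\gamma_\theta$.
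\end{theorem}

To deduce Theorem \ref{second}(i), take each $\rho_i$ slightly less than $s_i$. Then $\sum1/\rho_i>1$ and $\Gamma\lesssim Q^{-1}(\log Q)1_{\mathcal G}$, so Lemma \ref{arith}(ii) applies.

\section{Discretization}\label{s5}

We turn to Theorem \ref{third}, using the wave packet expansion of \cite[Section 4]{DTT}. A \emph{tile} is a rectangle
$$P=I_P\times\omega_P=2^k[m,m+1)\times2^{-k}[\tfrac l3,\tfrac l3+1),\qquad k,l,m\in\Z,\quad2^k\ge L.$$
Its central frequency is denoted by $\xi_P$. For exactly one $a\in\{0,1,2\}$ the interval $\omega_P-a/3$ is dyadic; we call $a$ the \emph{grid} of $P$.

Let $\chi_I(x):=(1+|x-c_I|^2/|I|^2)^{-1/2}$, where $c_I$ is the centre of $I$, and let $B_0$ be large. A function $\phi_P$ is a \emph{wave packet adapted to $P$} if $\hat\phi_P$ is supported in the concentric interval $0.8\omega_P$ and $|\phi_P|\lesssim|I_P|^{-1/2}\chi_{I_P}^{10B_0}$.

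Let $\mathbf S_\theta$ be the set of triples of tiles $(P_1,P_2,P_3)$ with a common time interval $I$ such that
\begin{equation}\label{tri}
|I||\xi_{P_1}+\xi_{P_2}+\xi_{P_3}|\le2,\qquad C_0-1\le|I||\xi_{P_2}-\xi_{P_1}-\theta|\le4C_0+1.
\end{equation}
Each tile occurs in $O(1)$ triples of $\mathbf S_\theta$. Note that the tiles themselves do not depend on $\theta$.

\begin{theorem}[Fourth reduction]\label{fourth}
Keep the hypotheses of Theorem \ref{third}, and let $B_0$ be sufficiently large. For $i=1,2,3$ let $|f_i|\le1_{E_i}$, let $\phi_{P,i}$ be adapted to $P$, and let $k_i:\R\to\Z$ be measurable. Put
\begin{equation}\label{coef}
a_i(P):=|I_P|^{-1/2}\big|\langle f_i,\phi_{P,i}1_{|I_P|>2^{k_i(\cdot)}}\rangle\big|.
\end{equation}
Then
$$\sum_\theta|\gamma_\theta|\sum_{\mathbf S_\theta}|I|a_1(P_1)a_2(P_2)a_3(P_3)\lesssim\|\Gamma\|_{\vec\rho}\lambda_1^{b_1}\lambda_2^{b_2}\prod_{i=1}^3|E_i|^{1/s_i}.$$
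\end{theorem}

\begin{proof}[Proof of Theorem \ref{third} assuming Theorem \ref{fourth}]
After linearizing the supremum, we must bound
$$\sum_\theta\gamma_\theta\sum_{2^k\ge L}\iint f_1(x+t)f_2(x-t)f_3(x)1_{k>k_3(x)}e(\theta t)\psi_k(t)\,dt\,dx.$$
Choose a Schwartz function $\phi$ with $\hat\phi$ supported in $[0.1,0.9]$ and $\sum_l|\hat\phi(\xi-l/3)|^2=1$. For each $k$, the functions $2^{-k/2}\phi(2^{-k}x-m)e(2^{-k}xl/3)$ form a Parseval frame. Expand $f_1$, $f_2$ and $f_31_{k>k_3}$ in this frame.

Consider three frame elements with indices $(m_i,l_i)$, and put $n_i:=m_i-m_3$. The double integral evaluated on them is
$$O\big(2^{-k/2}\|\psi\|_{(B)}(1+|n_1|+|n_2|)^{-B}\big).$$
On the Fourier side it is an integral over $\xi_1+\xi_2+\xi_3=0$ against $\hat\psi(2^k(\xi_2-\xi_1-\theta))$. It therefore vanishes unless \eqref{tri} holds.

Fix $n_1,n_2$. The $i$-th frame element, divided by $(1+|n_i|)^{10B_0}$, is adapted to the tile with indices $(k,l_i,m_3)$. Apply Theorem \ref{fourth} with $k_1=k_2=-1$. For $B=20B_0+5$ the resulting bounds are summable in $n_1,n_2$.
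\end{proof}

\section{Trees}\label{s6}

In this section we prove Theorem \ref{fourth}. We first state what is needed from \cite{DTT}. All tiles in that statement lie in one grid; a modulation reduces this to the dyadic case considered there.

A \emph{lacunary tree} is a set $\T$ of tiles, with a dyadic interval $I_\T$ and a frequency $\eta_\T$, such that $I_P\subseteq I_\T$ and $\dist(\omega_P,\eta_\T)\sim C_0|\omega_P|$ for $P\in\T$, and $|I_P|$ determines $\omega_P$. Distinct scales in our trees will differ by a factor at least $2^{C_1}$, where $C_1$ is large depending on $C_0$. A \emph{forest} is a finite family of pairwise disjoint lacunary trees such that
\begin{equation}\label{strong}
P\in\T,\quad P'\in\T'\ne\T,\quad\omega_P\subsetneq\omega_{P'}\quad\Longrightarrow\quad I_{P'}\cap I_\T=\emptyset.
\end{equation}

\begin{theorem}[Demeter, Tao and Thiele]\label{bessel}
Let $\varepsilon>0$, and let $B_0$ be large depending on $\varepsilon$. Let $|f|\le1_E$, and define $a(P)$ as in \eqref{coef}.
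\begin{itemize}
\item[(i)] Every lacunary tree satisfies
$$\Big(\frac1{|I_\T|}\sum_{P\in\T}|I_P|a(P)^2\Big)^{1/2}\lesssim\sup_I\frac1{|I|}\int_E\chi_I^{B_0},$$
where $I$ ranges over the dyadic intervals with $I_P\subseteq I\subseteq I_{P'}$ for some $P,P'\in\T$.
\item[(ii)] Let $\F$ be a forest and $\sigma>0$. Suppose that for each $\T\in\F$ and each dyadic $J$,
\begin{equation}\label{hyp}
\sum_{P\in\T}|I_P|a(P)^2\ge\sigma^2|I_\T|,\qquad\sum_{P\in\T,\,I_P\subseteq J}|I_P|a(P)^2\le4\sigma^2|J|.
\end{equation}
Then, for each dyadic $J$,
$$\sum_{\T\in\F}|I_\T|\lesssim\sigma^{-2-\varepsilon}|E|,\qquad\sum_{\T\in\F,\,I_\T\subseteq J}|I_\T|\lesssim\sigma^{-2-\varepsilon}|J|.$$
\end{itemize}
\end{theorem}

Part (i) is \cite[Proposition 6.2]{DTT}, written for the lacunary component of a multitile tree. Part (ii) comes from the maximal Bessel inequality \cite[Theorem 9.2]{DTT}. As shown in the proof of \cite[Theorem 9.1]{DTT}, that inequality verifies the two hypotheses of \cite[Corollary 9.7]{DTT}, with constants $O(\sigma^{-2}|E|)$ and $O(\sigma^{-2})$. The two conclusions of that corollary are the bounds above.

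\subsection{Selecting trees for one function}
Choose $\varepsilon>0$ so that $2+\varepsilon<\rho_3$ and $b_i<1-(2+\varepsilon)/\rho_i$ for $i=1,2$. Split the tiles according to the integer $l\ge0$ for which
\begin{equation}\label{class}
2^l\le1+\dist(I_P,E_3)/|I_P|<2^{l+1}.
\end{equation}
It suffices to prove Theorem \ref{fourth}, with an extra factor $2^{-l}$, for a finite set of tiles obeying \eqref{class}. In this subsection we fix $i$ and often omit it. Tiles with $a(P)=0$ are discarded.

Put $\pos(P,\eta):=|I_P|(\xi_P-\eta)$. A \emph{type} consists of a grid, a residue class of $\log_2|I_P|$ modulo $C_1$, and an integer $z$ with $C_0/4\le|z|\le5C_0$. There are $O(1)$ types. A tree of a given type is a set $\T$ of tiles in that grid and residue class, with $I_P\subseteq I_\T$ and $\pos(P,\eta_\T)\in[z,z+1)$. It is a lacunary tree.

The \emph{size} of a set of tiles is the supremum of the left side in Theorem \ref{bessel}(i) over the trees of all types contained in it. Singleton trees show that each $a(P)$ is at most the size. Condition \eqref{class} is inherited by dyadic intervals lying between two time intervals. So the initial sizes $\sigma_i^*$ satisfy
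\begin{equation}\label{sizes}
\sigma_i^*\lesssim\min(1,2^l\lambda_i)\quad(i=1,2),\qquad\sigma_3^*\lesssim2^{(1-B_0)l}.
\end{equation}

Let $\sigma$ run downwards through the powers of two not exceeding $\sigma^*$. At the start of stage $\sigma$, the remaining tiles have size at most $2\sigma$. Treat the types one after another. While the remaining tiles contain a tree of the current type satisfying the first inequality in \eqref{hyp}, do the following.
\begin{itemize}
\item Choose such a tree $\T$ for which $\operatorname{sgn}(z)\eta_\T$ is within $\min_P|I_P|^{-1}$ of its supremum. Add $\T$ to $\F_\sigma$, and move its tiles to $\mathbf L_\sigma$.
\item Move to $\mathbf O_\sigma$ all remaining $P$ with $I_P\subseteq I_\T$ and $|\pos(P,\eta_\T)|\le2$. Call them the \emph{companions} of $\T$.
\end{itemize}
After this stage the size is at most $\sigma$. Thus the sets $\mathbf L_\sigma\cup\mathbf O_\sigma$ partition the tiles, and each has size at most $2\sigma$.

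The trees of one type in $\F_\sigma$ form a forest. Indeed, suppose that \eqref{strong} fails. Scale separation gives $I_{P'}\subseteq I_\T$ and $|\pos(P',\eta_\T)|\le2$. Hence
$$\operatorname{sgn}(z)(\eta_\T-\eta_{\T'})\ge(C_0/4-3)/|I_{P'}|,$$
so $\T$ was chosen before $\T'$. But then $P'$ was removed no later than the companions of $\T$, a contradiction. Theorem \ref{bessel}(ii) therefore applies to each type, and its conclusions hold for $\F_\sigma$.

We now count the selected objects in frequency intervals of length $1/L$. Put $j(P):=\lfloor L\xi_P\rfloor$. For a dyadic interval $I$ define
$$\nu_{\sigma,j}(I):=\#\{\T\in\F_\sigma:I_\T\supseteq I,\ |L\eta_\T-j|\le6C_0\}+\sum_{\substack{P\in\mathbf L_\sigma\\ I_P\supseteq I,\ j(P)=j}}\frac{a(P)^2}{\sigma^2}.$$
Define $\nu_{\sigma,j}(x)$ in the same way, with $\{x\}$ in place of $I$. For $P\in\mathbf L_\sigma\cup\mathbf O_\sigma$, the tree responsible for removing $P$ shows that $\nu_{\sigma,j(P)}(I_P)\ge1$. In particular, $\nu_{\sigma,j}(x)$ is either zero or at least one. Set
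$$u_i(j,x):=\sum_\sigma\sigma\,\nu_{\sigma,j}(x)^{1/s_i}.$$

\begin{lemma}\label{norms}
We have $\|u_i\|_{L^{s_i}_x\ell^{\rho_i}_j}\lesssim(\sigma_i^*)^{1-(2+\varepsilon)/\rho_i}|E_i|^{1/s_i}$.
\end{lemma}

\begin{proof}
Let $n_\sigma:=\sum_{\T\in\F_\sigma}1_{I_\T}$ and $t:=s/\rho\in(1,2]$. Theorem \ref{bessel}(ii) gives $\|n_\sigma\|_1\lesssim\sigma^{-2-\varepsilon}|E|$, and also
$$\|n_\sigma\|_2^2\le2\sum_\T\sum_{\T':I_{\T'}\subseteq I_\T}|I_{\T'}|\lesssim\sigma^{-4-2\varepsilon}|E|.$$
Hence $\|n_\sigma\|_t\lesssim\sigma^{-2-\varepsilon}|E|^{1/t}$.

For $g\ge0$, the second inequality in \eqref{hyp} and the dyadic Carleson embedding give
$$\sum_{P\in\T}\frac{a(P)^2}{\sigma^2}\int_{I_P}g\lesssim\int_{I_\T}\M g.$$
Each tree is counted for $O(1)$ values of $j$. So $\int g\sum_j\nu_{\sigma,j}\lesssim\int n_\sigma\M g$, and by duality $\|\sum_j\nu_{\sigma,j}\|_t\lesssim\|n_\sigma\|_t$. Since $\nu_{\sigma,j}^{\rho/s}\le\nu_{\sigma,j}$, we conclude that
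$$\|u\|_{L^s\ell^\rho}\le\sum_\sigma\sigma\Big\|\sum_j\nu_{\sigma,j}\Big\|_t^{1/\rho}\lesssim\sum_{\sigma\le\sigma^*}\sigma^{1-(2+\varepsilon)/\rho}|E|^{1/s}.\qedhere$$
\end{proof}

\subsection{Domination of the model sum}
The functions $u_i$ were constructed without reference to $\theta$, but they control every $\mathbf S_\theta$. The next lemma is similar in spirit to the sparse bounds of \cite{CDO} for the untruncated transform.

\begin{lemma}\label{dom}
For all $\theta\in\R$ and $j_1,j_2,j_3\in\Z$,
$$\sum_{\substack{(P_1,P_2,P_3)\in\mathbf S_\theta\\ j(P_i)=j_i}}|I|\prod_{i=1}^3a_i(P_i)\lesssim\int\prod_{i=1}^3u_i(j_i,x)\,dx.$$
\end{lemma}

\begin{proof}
Fix the stages $\sigma_i$ at which the $P_i$ were removed, and let $\nu_i$ denote the function $\nu_{\sigma_i,j_i}$ belonging to $f_i$. Fix also, for each $i$, whether $P_i$ lies in $\mathbf L_{\sigma_i}$ or in $\mathbf O_{\sigma_i}$. Call $i$ \emph{lacunary} or \emph{overlapping} accordingly. Finally fix integers $n_i\ge0$ with $2^{n_i}\le\nu_i(I)<2^{n_i+1}$.

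Let $\mathbf S$ be the resulting set of triples, and $U$ the union of their time intervals. For $x\in U$, let $I_x$ be the smallest of these intervals that contains $x$. Put
$$Z:=\sum_{\mathbf S}|I|\prod_i\frac{a_i(P_i)}{\sigma_i},\qquad Y_i:=\sum_{\mathbf S}|I|\frac{a_i(P_i)^2}{\sigma_i^2}.$$
Since $a_i(P_i)\le2\sigma_i$, Cauchy--Schwarz gives $Z^2\lesssim Y_iY_{i'}$ whenever $i\ne i'$. We claim that
\begin{align}
Y_i&\lesssim2^{n_i}|U|&&\text{if $i$ is lacunary},\label{Y1}\\
Y_{i'}&\lesssim2^{n_i}|U|&&\text{if $i$ is overlapping and $i'\ne i$}.\label{Y2}
\end{align}
The first bound holds because $Y_i\lesssim\int_U\nu_i(I_x)\,dx$.

For the second, let $\T$ be a tree selected for $f_i$ at stage $\sigma_i$. Let $\mathbf S_\T$ consist of the triples in $\mathbf S$ for which $P_i$ is a companion of $\T$. Let $(\eta_1,\eta_2,\eta_3)$ be the unique solution of
$$\eta_1+\eta_2+\eta_3=0,\qquad\eta_2-\eta_1=\theta,\qquad\eta_i=\eta_\T.$$
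For a triple in $\mathbf S_\T$, the numbers $z_m:=\pos(P_m,\eta_m)$ satisfy $|z_i|\le2$. By \eqref{tri} they also satisfy
$$|z_1+z_2+z_3|\le2,\qquad C_0-1\le|z_2-z_1|\le4C_0+1.$$
These inequalities force $C_0/3\le|z_{i'}|\le5C_0-1$.

Let $J$ be a maximal time interval of $\mathbf S_\T$. By the last inequality, the tiles $P_{i'}$ with $I\subseteq J$ lie in $O(1)$ trees with top data $(J,\eta_{i'})$, one of each type. They belong to a set of size at most $2\sigma_{i'}$, so they contribute $O(|J|)$ to $Y_{i'}$. For fixed $\T$ the intervals $J$ are disjoint. If one of them contains $x$, then $I_\T\supseteq I_x$, and $\T$ is counted in $\nu_i(I_x)$. Thus $\sum_\T\sum_J|J|\le\int_U\nu_i(I_x)\,dx$, which proves \eqref{Y2}.

It follows that
\begin{equation}\label{pair}
Z\lesssim2^{(n_i+n_{i'})/2}|U|\qquad\text{for all }i\ne i'.
\end{equation}
Indeed, if both indices are lacunary or both are overlapping, use $Z^2\lesssim Y_iY_{i'}$. If $i$ is overlapping and $i'$ is lacunary, use $Z^2\lesssim Y_{i'}Y_{i''}$, where $i''$ is the third index.

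Take the geometric mean of the three bounds \eqref{pair}, giving the pair $\{i,i'\}$ the weight $1-2/s_{i''}$. This yields $Z\lesssim|U|\prod_i2^{n_i/s_i}$. On $U$ we have $\nu_i(x)\ge2^{n_i}$ for every $i$. So the sum of these bounds over $n_1,n_2,n_3$ is $O(\int\prod_i\nu_i^{1/s_i})$. Multiplying by $\sigma_1\sigma_2\sigma_3$ and summing over the stages proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fourth}]
Since $|I|\ge L$, condition \eqref{tri} forces $j_1+j_2+j_3=O(1)$ and $j_2-j_1=\lfloor L\theta\rfloor+O(1)$. Apply Lemma \ref{dom}. For each $x$, then apply the definition of $\|\Gamma\|_{\vec\rho}$ to $O(1)$ translates and reflections of the sequences $u_i(\cdot,x)$. By H\"older's inequality, Lemma \ref{norms} and \eqref{sizes}, the tiles obeying \eqref{class} contribute
\begin{align*}
&\lesssim\|\Gamma\|_{\vec\rho}\prod_i\|u_i\|_{L^{s_i}\ell^{\rho_i}}\\
&\lesssim\|\Gamma\|_{\vec\rho}(2^l\lambda_1)^{b_1}(2^l\lambda_2)^{b_2}2^{(1-B_0)l(1-(2+\varepsilon)/\rho_3)}\prod_i|E_i|^{1/s_i}.
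\end{align*}
For large $B_0$ this has the required factor $2^{-l}$.
\end{proof}

This proves Theorem \ref{third}, hence part (i) of Theorems \ref{second} and \ref{first}, and hence Theorem \ref{main}.

\section{Proof of Theorem \ref{second}(ii)}\label{s7}

For fixed $x$, the quantity $R^*_Kf(x)$ is the norm of a maximal Fourier multiplier; this is the point of view of \cite{DLTT}. We shall control it by the variation of a single function of the frequency.

We use Bourgain's inequality \cite[Section 4]{B1}: if $\Pi_k$ is the Fourier projection onto the $2^{-k}$-neighbourhood of a fixed set of $D$ points, then
$$\|\sup_k|\Pi_kg|\|_2\lesssim\log^2(2+D)\|g\|_2.$$

\begin{lemma}\label{mult}
Let $2<r<3$, and let $\Phi$ be smooth and supported in $[-4C_0,4C_0]$. Let $G$ be continuous on $\R$, and put $m_k:=2^kG*\Phi'(2^k\cdot)$. Then
$$\big\|\sup_k|(m_k\hat g)^\vee|\big\|_2\lesssim\|\Phi\|_{C^3}V^r(G)\|g\|_2.$$
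\end{lemma}

\begin{proof}
After shifting $k$ and normalizing, we may assume that $\Phi$ is supported in $[-1,1]$ and that $\|\Phi\|_{C^3}=V^r(G)=1$. As in \cite{CRS}, we approximate $G$ by step functions. Stopping each time $G$ has moved by $2^{-n}$ gives a step function with at most $2^{nr}$ jumps that is within $2^{-n}$ of $G$. By telescoping, it suffices to prove the operator bound $O_\varepsilon(D^{1/3+\varepsilon})$ when $|G|\le1$ and $G$ is a step function with $D$ jumps.

Let $\Xi$ be the set of jump points and $J_\xi$ the jump at $\xi$. Then
$$m_k(\beta)=\sum_{\xi\in\Xi}J_\xi\Phi(2^k(\beta-\xi)).$$
Put $D_1:=\lceil D^{1/3}\rceil$, and let $\Xi'$ consist of every $D_1$-th point of $\Xi$, starting with the first.

Let $m'_k$ be the part of the sum with $\dist(\xi,\Xi')\le2^{-k}$. The components of the $2^{-k}$-neighbourhood of $\Xi'$ have length at least $2^{1-k}$, so $O(1)$ of them contribute at a given $\beta$. The sum of the $J_\xi$ over any interval has modulus at most $2$. Summation by parts therefore gives $|\partial^am'_k|\lesssim2^{ka}$ for $a\le2$. Moreover, the support of $m'_k$ has measure $O(D^{2/3}2^{-k})$. For $1<u<2$, the Hausdorff--Young inequality gives
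$$\|(1+|2^{-k}t|^2)(m'_k)^\vee(t)\|_{u'}\lesssim(D^{2/3}2^{-k})^{1/u}.$$
Hence $|(m'_k\hat g)^\vee|\lesssim D^{2/(3u)}(\M|g|^u)^{1/u}$, uniformly in $k$. This is acceptable for $u$ close to $2$.

For the remaining terms, split $\Xi\setminus\Xi'$ into $D_1$ classes, each with at most one point in every component of $\R\setminus\Xi'$. It is enough to bound the contribution of one class by $O(\log^2(2+D))$.

Let $k_\xi$ be least with $2^{-k_\xi}<\dist(\xi,\Xi')$. The point $\xi$ contributes when $k\ge k_\xi$, and the intervals $\{|\beta-\xi|\le2^{-k_\xi}\}$ are disjoint. Replace $\Phi(2^k(\beta-\xi))$ by $\Phi(0)1_{|\beta-\xi|\le2^{-k-1}}$. The error is $O(2^k|\beta-\xi|1_{|\beta-\xi|\le2^{-k}})$. It is square summable in $k$ uniformly in $\beta$, so Plancherel's theorem handles it.

Define $\hat g_\xi(\beta):=J_\xi1_{|\beta-\xi|\le2^{-k_\xi-1}}\hat g(\beta)$. On the support of $\hat g_\xi$, the nearest point of the class is $\xi$. So, with $\Pi_k$ formed from the class, what remains is $\Phi(0)$ times
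$$\Pi_{k+1}\sum_\xi g_\xi-\sum_{\xi:k_\xi>k}g_\xi.$$
Bourgain's inequality controls the first term. The $g_\xi$ are orthogonal, so the Rademacher--Menshov inequality controls the second.
\end{proof}

Define
\begin{align*}
G_0(x,\beta)&:=\int_{\beta-1/L}^\beta\hat f(\xi)e(x\xi)(1-L(\beta-\xi))\,d\xi,\\
G(x,\beta)&:=\sum_\theta\gamma_\theta G_0(x,\beta-\theta).
\end{align*}
The next lemma is a major arc estimate of the kind studied in \cite{FKMS}. We prove the form we need by Bourgain's entropy method \cite{B1}, which is also used there.

\begin{lemma}\label{carl}
We have $\|V^{11/4}(G(x,\cdot))\|_{L^2_x}\lesssim Q^{-c}\|f\|_2$.
\end{lemma}

\begin{proof}
Let $v(j,x)$ be the $V^{5/2}$ norm on $[\frac{j-2}L,\frac{j+2}L]$ of the function
$$F_j(\beta):=\int_{(j-2)/L}^\beta\hat f(\xi)e(x\xi)\,d\xi.$$
The variation norm Carleson theorem \cite{OSTTW} states that, for $r>2$, the $V^r$ norm of the partial Fourier integrals is bounded on $L^2$. Applying it to the Fourier projections of $f$ onto these intervals gives $\|v\|_{L^2\ell^2}\lesssim\|f\|_2$.

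On $[\frac{j-1}L,\frac{j+1}L]$ we have $G_0(x,\beta)=L\int_0^{1/L}(F_j(\beta)-F_j(\beta-u))\,du$. So the $V^{5/2}$ norm of $G_0(x,\cdot)$ there is at most $2v(j,x)$. Integration by parts against $F_j$ gives, on the same interval,
\begin{equation}\label{shift}
G_0(x+t,\beta)=e(t\beta)G_0(x,\beta)+O(|t|v(j,x)/L).
\end{equation}

Fix $x$, and consider the path $\vec z(\beta):=(\gamma_\theta G_0(x,\beta-\theta))_{\theta\in\Theta}$ in $\ell^1(\Theta)$. Its $V^{5/2}$ norm on $[\frac jL,\frac{j+1}L]$ is
$$O\big(Q^{-1}(\log Q)(1_{\mathcal G}*v(\cdot,x))(j)\big).$$
Its norm on $\R$ is controlled by the $\ell^{5/2}$ sum of these local norms. By Lemma \ref{arith}(i) with $s=5$, it is therefore $O(Y)$, where $Y:=(\log Q)^C\|v(\cdot,x)\|_{\ell^2}$. In particular,
\begin{equation}\label{V52}
V^{5/2}(G(x,\cdot))\lesssim Y.
\end{equation}
It also follows that, for $0<\lambda<1$, the path has a $\lambda Y$-net in $\ell^1$ consisting of $O(\lambda^{-5/2})$ of its points.

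The points of $\Theta$ are $Q^{-2}$-separated. So for each $\beta$ the large sieve inequality gives
$$Q^{-2}\int_0^{Q^2}\Big|\sum_\theta z_\theta(\beta)e(-t\theta)\Big|^2dt\lesssim\sum_\theta|z_\theta(\beta)|^2\lesssim Q^{-2}Y^2.$$
By \eqref{shift}, for $0\le t\le Q^2$ we have
$$|G(x+t,\beta)|=\Big|\sum_\theta z_\theta(\beta)e(-t\theta)\Big|+O(Q^2Y/L).$$
Passing to the net, and taking $\lambda=Q^{-4/9}$, we obtain
$$Q^{-2}\int_0^{Q^2}\sup_\beta|G(x+t,\beta)|^2dt\lesssim(\lambda^2+\lambda^{-5/2}Q^{-2})Y^2\lesssim Q^{-8/9}Y^2.$$
Integrate in $x$, and combine the result with \eqref{V52} by means of \eqref{logconv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}(ii)]
Fix $x$, and put $b(t):=f(x+t)W(t)$ and $\vartheta(t):=L\int_0^{1/L}e(ut)\,du$. Then $\partial_\beta G(x,\beta)$ is the Fourier transform of $b(1-\vartheta)$. Up to a reflection, the operators defining $R^*_Kf(x)$ have the multipliers
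$$\widehat{bK_k}=2^kG(x,\cdot)*\hat K'(2^k\cdot)+\widehat{b\vartheta K_k}.$$
Since $|\vartheta(t)|\le\min(1,L/|t|)$ and $|W|\lesssim Q^2$, we have
$$\|b\vartheta K_k\|_1\lesssim Q^2Lk2^{-k}\|K\|_{(B)}\M f(x).$$
The sum of these bounds over $2^k\ge L^2$ is $O(Q^{-1}\|K\|_{(B)}\M f(x))$. For the first term use Lemma \ref{mult}, noting that $\|\hat K\|_{C^3}\lesssim\|K\|_{(B)}$. Altogether,
$$R^*_Kf(x)\lesssim\|K\|_{(B)}\big(V^{11/4}(G(x,\cdot))+Q^{-1}\M f(x)\big).$$
Lemma \ref{carl} now gives the claim, and with it Theorem \ref{return}.
\end{proof}

\section{Appendix: the unweighted series}

Here we justify Theorem \ref{known}(i). The estimate for the averages on $\Z$, with $r$ large, is proved in \cite[Section 2]{DOP} for integer $N$ and sums over $0\le n<N$. For $r>1$, passing to our normalization and to real $N$ changes the $V^r$ norm by at most a multiple of the maximal function. So $r_*<\infty$, and it remains to treat $H^1_N$ for $r>r_*$.

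Let $\zeta$ be even and smooth, equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $[-1,1]$. Put $K(t):=\zeta(t)/t$. For $\xi\ne0$ and $n\ge1$,
$$|\hat K(\xi)|\lesssim\min(1,|\xi|^{-1}),\qquad|\hat K^{(n)}(\xi)|\lesssim_n\min(|\xi|^{1-n},|\xi|^{-1-n}).$$
Under these conditions, \cite[Theorem 1.3]{DOP} gives \eqref{var} on $\R$, for every $r>2$, for the operators $\int f(x+t)g(x-t)N^{-1}K(t/N)\,dt$.

Apply this to the step functions $\tilde f,\tilde g$ of Section \ref{s3}, with $N\ge\frac12$. Let $m\in\Z$ and $|x-m|\le\frac1{16}$. The value at $x$ is $\frac14-2|x-m|$ times
$$\sum_nf(m+n)g(m-n)N^{-1}K(n/N),$$
plus an error whose $V^1$ norm is $O(\sum_{n\ne0}n^{-2}|f(m+n)g(m-n)|)$. The maximal averages control this error. Hence the smoothly truncated sums satisfy \eqref{var} on $\Z$.

The odd function $K-\kappa^H$ equals $\int s^{-1}1_{(0,s]}\,d\omega(s)$ on $(0,\infty)$, for a finite signed measure $\omega$ on $[\frac12,1]$. Its contribution is
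$$\int\big(A^1_{sN}(f,g)-A^1_{sN}(g,f)\big)\,d\omega(s),$$
whose variation is bounded pointwise by that of the averages. So the sums over $|n|>N$ satisfy \eqref{var}. For $N\ge\frac12$, the operator $H^1_N$ is the difference of these sums at $\frac12$ and at $N$, and the claim follows.

\end{document}
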